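\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Uniqueness in electromagnetic inverse source problems\\ with unknown media and phaseless data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the multi-frequency inverse source problem for the Maxwell equations when the medium is unknown and the phase is not measured. The data are the intensity and polarization of the far field of one unknown source, on an open set of directions and an interval of wave numbers. For a generic smooth anisotropic medium and a generic source, these data determine the full boundary admittance map. Consequently they determine isotropic permittivity and permeability, and the source up to its unavoidable ambiguities. For anisotropic media with scalar impedance the same holds up to a change of variables. No condition on rays and no reference source is used, and the competing medium and source need not be generic. The main step is to prove that the resonant states of a generic body of arbitrary shape are complete inside it. We also obtain global uniqueness for electromagnetic backscattering within a residual set of media.
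\end{abstract}

\section{Introduction}

This paper concerns the recovery of an electromagnetic source, and of the body which contains it, from radiation observed at many wave numbers. When the body is known, Isakov and Wang \cite{IW} proved that the tangential fields on a part of its boundary determine a divergence-free source, provided that the permittivity is a scalar multiple of the permeability. In biomedical imaging, geophysics and optics the body is usually as unknown as the source, and optical detectors do not record the phase. We show that, generically, neither piece of information is needed.

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary, outer unit normal $\nu$ and connected $\R^3\setminus\bar\Omega$. A \emph{medium} is a pair $(\ep,\mu)$ of real symmetric positive definite matrix functions of class $C^1(\R^3)$ which equal $I_3$ outside $\Omega$. A \emph{source} is a pair $J_\ep,J_\mu\in L^2(\Omega)^3$, extended by zero. For $\omega>0$ let $(E,H)$ be the solution of
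\begin{equation}\label{max}
\curl E-i\omega\mu H=J_\mu,\qquad \curl H+i\omega\ep E=J_\ep\qquad\text{in }\R^3
\end{equation}
with the Silver--M\"uller radiation condition. Its far field is defined by $E(r\theta)=r^{-1}e^{i\omega r}E_\infty(\theta,\omega)+O(r^{-2})$. Our data are
\begin{equation}\label{stokes}
E_\infty(\theta,\omega)\otimes\overline{E_\infty(\theta,\omega)},\qquad \theta\in\Sigma,\quad K_*<\omega<K,
\end{equation}
where $\Sigma\subset S^2$ is any nonempty open set and $0\le K_*<K$. These are the Stokes parameters, that is, the intensities seen through polarizers. No relative phase between different directions or wave numbers is measured.

The \emph{admittance map} of a medium sends $E\times\nu$ to $H\times\nu$ on $\partial\Omega$ for source-free solutions in $\Omega$. It is defined for all $\omega\in\C$ outside a discrete real set, and it contains the outcome of every active experiment. A medium has \emph{scalar impedance} if $\ep=\lambda\mu$ for a scalar function $\lambda$. This is the structure assumption of \cite{IW}. A diffeomorphism $\Phi$ of $\bar\Omega$ which fixes $\partial\Omega$ pointwise acts on tensors and currents by
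\begin{equation}\label{push}
\Phi_*\ep=\frac{D\Phi\,\ep\,D\Phi^T}{\det D\Phi}\circ\Phi^{-1},\qquad
\Phi_*J_\ep=\frac{D\Phi\,J_\ep}{\det D\Phi}\circ\Phi^{-1},
\end{equation}
and likewise on $\mu,J_\mu$. This does not change the exterior fields.

Let $\cE$ be the Fr\'echet space of real $C^\infty(\R^3)$ functions vanishing outside $\Omega$. A set is \emph{residual} if it contains a countable intersection of open dense sets. We fix an arbitrary smooth medium $(a,\mu)$ and consider the media
\begin{equation}\label{class}
(\ep,\mu)=(e^{\ell}a,\mu),\qquad \ell\in\cE.
\end{equation}
Only the scalar factor $e^\ell$ will be generic, so isotropy and scalar impedance are preserved. Our first main result is the following.

\begin{theorem}\label{thm1}
There is a residual set $\cR\subset\cE$ such that for each medium \eqref{class} with $\ell\in\cR$ the following holds for a residual set of sources $(J_\ep,J_\mu)\in\cE^6$. Let $(\ep',\mu')$ be any medium and $(J_\ep',J_\mu')$ any source which produce the same data \eqref{stokes}. Then:
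\begin{itemize}
\item[\rm(a)] The two media have the same admittance maps at all wave numbers.
\item[\rm(b)] If both media are isotropic, then $\ep'=\ep$, $\mu'=\mu$, and
\begin{equation}\label{gauge}
J_\ep'=cJ_\ep+\ep\nabla q_1,\qquad J_\mu'=cJ_\mu+\mu\nabla q_2
\end{equation}
for a constant $c$ with $|c|=1$ and some $q_1,q_2\in H_0^1(\Omega)$.
\item[\rm(c)] If both media are smooth and have scalar impedance, the conclusion of {\rm(b)} holds after a transformation \eqref{push} of the second medium and source.
\end{itemize}
\end{theorem}

The ambiguities \eqref{gauge} cannot be removed, since $c$ is invisible in \eqref{stokes} and the gradient terms do not radiate. Some exceptional media must also be excluded. In Section~\ref{sec6} we construct an inhomogeneous isotropic medium containing a source which radiates, at all wave numbers, exactly like a source in vacuum.

The second main result is the reason behind the first. The solution operator of \eqref{max} continues meromorphically in $\omega$. Its nonzero poles $\omega_j$ are the \emph{resonances}, and the corresponding outgoing source-free solutions $(E_j,H_j)$ are the \emph{resonant states}, or quasinormal modes. Precise definitions are in Section~\ref{sec2}.

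\begin{theorem}\label{thm2}
For $\ell\in\cR$ all resonances are simple, and the restrictions of the resonant states to $\Omega$ span a dense subspace, in the norm of $H(\curl,\Omega)^2$, of
\[
\cD=\{(E,H)\in H(\curl,\Omega)^2:\ \Div(\ep E)=\Div(\mu H)=0\ \text{in }\Omega\}.
\]
\end{theorem}

When the phase is measured, the condition on the source becomes explicit. We can then also treat the \emph{backscattering data} $q\cdot E^s_\infty(\theta,\omega)$, where $q\perp\theta$ and $E^s$ is the scattered field of the incident wave $qe^{-i\omega\theta\cdot x}$.

\begin{theorem}\label{thm3}
Let $\ell\in\cR$.
\begin{itemize}
\item[\rm(i)] Suppose that a source satisfies
\begin{equation}\label{excite}
\int_\Omega(J_\ep\cdot E_j+J_\mu\cdot H_j)\,dx\ne0\qquad\text{for all }j.
\end{equation}
If another medium and source give the same $E\times\nu$ and $H\times\nu$ on a nonempty open set $\Gamma\subset\partial\Omega$ for $K_*<\omega<K$, then {\rm(a)--(c)} hold with $c=1$.
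\item[\rm(ii)] If another medium has only simple resonances and has the same backscattering data for $\theta\in\Sigma$ and $K_*<\omega<K$, then {\rm(a)} and the assertions about the media in {\rm(b), (c)} hold.
\end{itemize}
\end{theorem}

The data in (i) are exactly those of \cite[Theorem 1.1]{IW}. Condition \eqref{excite} excludes countably many closed proper subspaces. This remains true among real divergence-free sources, because no resonant state is curl-free in $\Omega$. By Theorem~\ref{thm2}, part (ii) applies to any two of our generic media, also when they come from different $(a,\mu)$.

For known media, the multi-frequency source problem and its increasing stability were studied in \cite{BLT,CIL,BLZ,IW}. Recovery of the medium together with the source is best known from photoacoustic tomography. Uniqueness there has been proved under harmonicity, invariance in one direction, monotonicity, or a prescribed relation between the unknowns \cite{LU,KU,Mo}. For the Maxwell system under structural assumptions see \cite{DLU}. Closest in spirit to this paper are the works of Feizmohammadi \cite{F} in one dimension and of Feizmohammadi and Krupchyk \cite{FK} on closed manifolds with known metric. The idea of extracting unnormalized spectral data from one passive measurement appears there. Earlier phaseless results use many controlled sources \cite{Kl}, known additional scatterers \cite{No}, or reference sources \cite{ZGLL}. For backscattering by potentials there are generic local results \cite{ER}, results for generic pairs \cite{St}, and results under angular control \cite{RU}. Wang \cite{W} treated Maxwell media close to constants. Completeness of resonant states is classical for one-dimensional cavities \cite{LLY} and for spheres. For resonators of general shape it is stated as a conjecture in the reviews \cite{La,Sa}.

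Our proof of completeness follows the scheme of Keldysh \cite{Ke}: a functional which annihilates all resonant states produces an entire function, and one must bound its growth. The difficulty is that the free resolvent grows exponentially in the lower half-plane. By reciprocity, the derivative of a diagonal matrix element of the resolvent with respect to the medium is quadratic in the field, whereas the matrix element itself is linear. A form of Nevanlinna's lemma on the logarithmic derivative therefore bounds the field for most media. The relevant quadratic expression can vanish for nonzero complex vectors, and we overcome this by a small rapid oscillation of the medium. Averaging over media to control resolvents or resonances was used in \cite{AM,CH,Sj}, and generic simplicity for scalar operators is due to Klopp and Zworski \cite{KZ}. The recovery of inner products from boundary values is the Blagoveshchenskii idea from the boundary control method, see \cite{KLS}. The use of complex zeros in phase retrieval is classical \cite{Wa}.

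Section~\ref{sec2} continues the direct problem to complex wave numbers, with bounds. In Section~\ref{sec3} we construct $\cR$. Theorems~\ref{thm2} and \ref{thm3} are proved in Section~\ref{sec4}, and Theorem~\ref{thm1} in Section~\ref{sec5}.

\section{Quantitative analytic continuation}\label{sec2}

Put
\[
X=(E,iH),\quad J=(iJ_\ep,J_\mu),\quad M=\diag(\ep,\mu),\quad V=M-I,\quad L(X_1,X_2)=(\curl X_2,\curl X_1).
\]
Then \eqref{max} reads $(L-\omega M)X=J$. The operators $\nabla$ and $\Div$ act on each of the two halves. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $\langle X,Z\rangle=\int_\Omega X\cdot Z\,dx$, with no complex conjugation. The letter $C$ denotes constants which may change from line to line.

The operator $\cA=M^{-1}L$ with domain $H(\curl,\R^3)^2$ is self-adjoint in $L^2(\R^3;M\,dx)$. In particular,
\begin{equation}\label{dark}
\omega\notin\R,\quad (L-\omega M)X=0\ \text{in }\R^3,\quad X=0\ \text{outside }\Omega\quad\Longrightarrow\quad X=0.
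\end{equation}

Let $G_\omega$ be convolution with $e^{i\omega|x|}/(4\pi|x|)$ and let
\[
\cG(\omega)=(\omega L+\omega^2+\nabla\Div)G_\omega,\qquad\omega\in\C.
\]
Since $L^2=-\Delta+\nabla\Div$, we have $(L-\omega)\cG=\cG(L-\omega)=\omega$ on compactly supported distributions. For $\omega>0$ the scattering problem is equivalent to the equation
\begin{equation}\label{LS}
Y=\cG(\omega)(J+VY),\qquad Y=\omega X.
\end{equation}
We consider \eqref{LS} in $L^2(\Omega)$ for all $\omega\in\C$, and always extend $Y$ to $\R^3$ by its right side. Then $(L-\omega M)Y=\omega J$ in $\R^3$. If $\Im\omega>0$, the extension decays exponentially and $Y=\omega(\cA-\omega)^{-1}M^{-1}J$. With $(g_1,g_2)=g=J+VY$, the far field is
\begin{equation}\label{far}
E_\infty(\theta,\omega)=\frac{\omega}{4\pi}\int_\Omega e^{-i\omega\theta\cdot y}\big(g_1-(\theta\cdot g_1)\theta+i\theta\times g_2\big)\,dy.
\end{equation}
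For any $g\in L^2(\Omega)$ and complex $\omega\ne0$, the values of this integral on $S^2$ determine $\cG(\omega)g$ outside $\Omega$. This follows for large $|x|$ from the spherical harmonic expansion of the kernel, and then on the connected exterior by analyticity.

Note that $\cG(0)=-\Pi$, where $\Pi$ is the orthogonal projection of $L^2(\R^3)$ onto gradients. Fix a ball $B$ centered at $0$ which contains the $1$-neighbourhood of $\Omega$.

\begin{lemma}\label{split}
For $r\ge2$ and $|\omega|\le r$, the operator $\cG(\omega):L^2(\Omega)\to L^2(B)$ equals $-\Pi+R_1+R_2$, where $\|R_1\|_{L^2\to H^1(B)}\le r^C$, $\|R_2\|\le e^{Cr}$, and the range of $R_2$ consists of polynomials of degree at most $Cr$. Moreover, with $\Omega_r=\{x:\dist(x,\Omega)<r^{-2}\}$,
\begin{equation}\label{markov}
\|\cG(\omega)g\|_{L^2(\Omega_r)}\le r^C\big(\|\cG(\omega)g\|+\|g\|\big).
\end{equation}
\end{lemma}

\begin{proof}
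Choose $\kappa=\pm\omega$ with $\Im\kappa\ge0$. The kernel of $G_\kappa$ is bounded by $1/(4\pi|x|)$. Interior estimates for
\[
-\Delta G_\kappa g=g+\omega^2G_\kappa g,\qquad -\Delta(G_\kappa-G_0)g=\omega^2G_\kappa g
\]
show that $(\omega L+\omega^2+\nabla\Div)G_\kappa+\Pi$ maps $L^2(\Omega)$ to $H^1(B)$ with norm at most $r^C$. If $\kappa=-\omega$, we must add the contribution of $G_\omega-G_{-\omega}$, whose kernel is $i\sin(\omega|x-y|)/(2\pi|x-y|)$. This contribution is entire in $x$ and bounded by $e^{Cr}\|g\|$ on the complex ball of four times the radius of $B$. Its Taylor polynomial of degree $d$ approximates it in $H^1(B)$ within $2^{-d}e^{Cr}\|g\|$. Take $d$ to be a large multiple of $r$, let $R_2g$ be this polynomial, and put the remainder into $R_1$.

Each point of $\Omega_r$ is within $r^{-2}$ of a ball of fixed radius contained in $\Omega$. By the Chebyshev and Markov inequalities on that ball, a polynomial $f$ of degree at most $d$ satisfies $\sup_{\Omega_r}|f|\le Cd^3e^{Cd/r}\|f\|$. Applying this to $R_2g=\cG g+\Pi g-R_1g$ gives \eqref{markov}.
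\end{proof}

Let $A(\omega)=I-\cG(\omega)V$ on $L^2(\Omega)$. For the moment we allow bounded complex symmetric $M$ with $\Re M\ge c_0>0$. In $L^2(\R^3)$ the equation $Y+\Pi VY=F$ means
\[
(I-\Pi)Y=(I-\Pi)F,\qquad \Pi MY=\Pi F.
\]
By the Lax--Milgram lemma it is uniquely solvable. Since $V=0$ outside $\Omega$, it follows that $A(0)$ is invertible, with a bound depending only on $c_0$ and $\|M\|_\infty$. Thus
\[
A(\omega)=A(0)(I-\cK(\omega)),\qquad \cK(\omega)=A(0)^{-1}(\cG(\omega)+\Pi)V.
\]
The embedding $H^1(\Omega)\subset L^2(\Omega)$ has singular values $O(j^{-1/3})$. So $\cK$ is entire with values in the Schatten class of order $4$, and $\cK(0)=0$. By the analytic Fredholm theorem the solution operator of \eqref{LS},
\[
T(\omega)=A(\omega)^{-1}\cG(\omega),
\]
is meromorphic on $\C$ and regular at $0$. As $\cG$ and $V$ are symmetric for $\langle\cdot,\cdot\rangle$, we have
\begin{equation}\label{recip}
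\langle Tg,h\rangle=\langle g,Th\rangle,\qquad A^{-1}=I+TV,\qquad \dot T=T\dot VT,
\end{equation}
where the dot denotes the derivative with respect to a parameter of the medium.

Put $D=\det(I-\cK^4)$. Both $|D|$ and $\|D(I-\cK^4)^{-1}\|$ are at most $\prod_j(1+s_j(\cK)^4)$, where $s_j$ are the singular values; see \cite[Chapters II, IV, V]{GK}. By Lemma~\ref{split}, $s_j(\cK)\le e^{Cr}$ for all $j$ and $s_j(\cK)\le r^Cj^{-1/3}$ for $j\ge Cr^3$. Since $(I-\cK)^{-1}=(I+\cK+\cK^2+\cK^3)(I-\cK^4)^{-1}$, we obtain
\begin{equation}\label{det}
D(0)=1,\qquad |D(\omega)|+\|D(\omega)T(\omega)\|\le\exp(r^C)\quad\text{for }|\omega|\le r.
\end{equation}
Here $D$ and $DT$ are holomorphic in $(\omega,M)$, and $C$ depends only on $\Omega$, $c_0$ and $\|M\|_\infty$.

We return to real media. A \emph{resonance} is a point where $A(\omega)$ has a kernel, that is, a zero of the regularized determinant $\det_4(I-\cK(\omega))$. The nonzero elements of the kernel, extended by \eqref{LS} with $J=0$, are the \emph{resonant states}. There are no resonances with $\Im\omega>0$, by self-adjointness. There are none on $\R$, by Rellich's lemma and unique continuation for Lipschitz anisotropic media \cite{NW}.

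A resonance is \emph{simple} if it is a simple zero of the regularized determinant. By the Gohberg--Sigal factorization \cite[Appendix C]{DZ}, this holds exactly when $A^{-1}$ has a first order pole with residue of rank one. By \eqref{recip} it is equivalent to ask the same of $T$. In that case the resonant state $X_j$ can be normalized so that
\begin{equation}\label{res}
T(\omega)J=\frac{\langle J,X_j\rangle}{\omega-\omega_j}X_j+\text{a holomorphic function near }\omega_j.
\end{equation}
Condition \eqref{excite} says that $\langle J,X_j\rangle\neq0$.

\section{Generic media}\label{sec3}

Fix a countable set $\mathcal J\subset C_0^\infty(\Omega)^6$ which is dense in $L^2(\Omega)^6$. The next theorem defines $\cR$.

\begin{theorem}\label{generic}
There is a residual set $\cR\subset\cE$ such that, for $\ell\in\cR$, all resonances of \eqref{class} are simple, and for each $J\in\mathcal J$ there are arbitrarily large $\rho$ with no resonance on $|\omega|=\rho$ and
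\begin{equation}\label{growth}
\int_0^{2\pi}\log\big(1+\|T(\rho e^{i\vartheta})J\|\big)\,d\vartheta<\sqrt\rho.
\end{equation}
\end{theorem}

We need two lemmas. The first gives a family of nearby media in which finitely many quadratic moments control every solution.

\begin{lemma}\label{moments}
Let $\ell^0\in\cE$ and let $p\ge2$ be an even integer. There is $C$ such that for all large $r$ there are $s\in1+\cE$ and real $\varphi_1,\dots,\varphi_N\in C_0^\infty(\Omega)$, $N\le r^C$, with the following properties. The functions $s_t=s+\sum t_i\varphi_i$ satisfy
\begin{equation}\label{near}
\|s_t-e^{\ell^0}\|_{C^p}\le1/r\qquad\text{for }t\in\C^N,\ \max|t_i|\le4.
\end{equation}
If $t\in[-1,1]^N$, $1/r\le|\omega|\le r$, $J\in C_0^\infty(\Omega)^6$, and $Y=(Y_1,Y_2)$ solves \eqref{LS} for the medium $(s_ta,\mu)$, then
\begin{equation}\label{mom}
\|Y\|^2\le r^C\Big(\max_i\Big|\int_\Omega\varphi_i\,aY_1\cdot Y_1\,dx\Big|+\|J\|_{C^{p+2}}^2\Big).
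\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=r^b$, where $b\ge2$ will be chosen at the end. Until then all constants are independent of $r$ and $\Lambda$. Take $\chi\in C_0^\infty(\Omega)$ with $|\partial^\alpha\chi|\le C_\alpha\Lambda^{|\alpha|}$ and $\chi=1$ where $\dist(x,\R^3\setminus\Omega)\ge1/\Lambda$. Set
\[
\log s=\ell^0+\Lambda^{-p-3/2}\chi\sum_{k=1}^3\cos(\Lambda x_k).
\]
Fix a smooth $\psi\ge0$ supported in the unit ball, with integral $1$. For $z\in2\pi\Lambda^{-1}\mathbb Z^3$ with $\dist(z,\R^3\setminus\Omega)\ge2/\Lambda$, put $\psi_z(x)=\Lambda^3\psi(\Lambda(x-z))$. Let $P=\sum a_{ij}\partial_i\partial_j$ and let $P^T$ be its formal transpose. The functions $\varphi_i$ are
\[
\varphi_{z,k}=\Lambda^{-2p-8}P^T\partial_k^p\psi_z,\qquad k=1,2,3.
\]
There are at most $C\Lambda^3$ of them. Their supports are disjoint for different $z$, so $\|\sum t_i\varphi_i\|_{C^{p+2}}\le C/\Lambda$. This gives \eqref{near}.

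Now let $t$ be real and $\ell=\log s_t$. The function $\log s$ is bounded in $C^{p+1,1/2}$ and is $O(\Lambda^{1/2})$ in $C^{p+2}$. Hence $\ell-\log s=\log(1+s^{-1}\sum t_i\varphi_i)$ is bounded in $C^{p+2}$. With $\mathbf e_k$ the coordinate vectors, it follows that
\begin{equation}\label{ell}
\|\ell\|_{C^{p+1,1/2}}\le C,\qquad
\partial_k^p\nabla^2\ell=\pm\Lambda^{1/2}\cos(\Lambda x_k)\,\mathbf e_k\otimes\mathbf e_k+O(1)\quad\text{on }\operatorname{supp}\psi_z.
\end{equation}
In $\R^3$ the field $Y$ satisfies the elliptic system
\begin{equation}\label{divcurl}
\begin{aligned}
\curl Y_1&=\omega(\mu Y_2+J_2),&\Div(aY_1)&=-\nabla\ell\cdot aY_1-e^{-\ell}\Div J_1,\\
\curl Y_2&=\omega(e^\ell aY_1+J_1),&\Div(\mu Y_2)&=-\Div J_2.
\end{aligned}
\end{equation}
Put $S=\|Y\|+\|J\|_{C^{p+2}}$. By \eqref{markov}, $\|Y\|_{L^2(\Omega_r)}\le r^CS$. On balls of radius $r^{-2}$, rescaled to unit size, the principal coefficients of \eqref{divcurl} are uniformly smooth and the others are uniformly bounded in $C^{p,1/2}$. Interior Schauder estimates therefore give
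\begin{equation}\label{schauder}
\|Y\|_{C^{p+1}(\bar\Omega)}\le r^{C_0}S,
\end{equation}
with $C_0$ independent of $\Lambda$.

The $k$th component of $PY_1$ differs from $\partial_k\Div(aY_1)$ by first derivatives of $\curl Y_1$ and terms of order at most one in $Y_1$, all with fixed smooth coefficients. So \eqref{ell}--\eqref{schauder} yield
\[
PY_1=-(\nabla^2\ell)aY_1+w,\qquad\|w\|_{C^p(\bar\Omega)}\le Cr^{C_0+1}S.
\]
Also, $P(aY_1\cdot Y_1)-2aY_1\cdot PY_1$ is quadratic in $(Y_1,\nabla Y_1)$. Apply $\partial_k^p$. Only one term contains $p+2$ derivatives of $\ell$, and on $\operatorname{supp}\psi_z$ we find
\[
\partial_k^pP(aY_1\cdot Y_1)=\mp2\Lambda^{1/2}\cos(\Lambda x_k)(aY_1)_k^2+O(r^{2C_0+1}S^2).
\]
Integrate against $\psi_z$. We have $\int\psi_z\cos(\Lambda x_k)\,dx\ge\cos1$. The function $(aY_1)_k^2$ has Lipschitz constant $O(r^{2C_0}S^2)$ on $\bar\Omega$, and every point of $\Omega$ is within $C/\Lambda$ of some $z$. Writing $\mathfrak m$ for the maximum in \eqref{mom}, we obtain
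\[
\sup_\Omega|Y_1|^2\le C\Lambda^{2p+8}\mathfrak m+C\Lambda^{-1/2}r^{2C_0+1}S^2.
\]
Next, $|Y_2|\le Cr|\nabla Y_1|+C|J|$ because $|\omega|\ge1/r$. The interpolation inequality $\|Y_1\|_{C^1}^2\le C\|Y_1\|_{C^0}\|Y_1\|_{C^2}$ on $\bar\Omega$ and \eqref{schauder} then give
$S\le Cr^{C_0+2}\sup_\Omega|Y_1|+C\|J\|_{C^{p+2}}$. Consequently
\[
S^2\le Cr^{2C_0+4}\Lambda^{2p+8}\mathfrak m+C\Lambda^{-1/2}r^{4C_0+5}S^2+C\|J\|^2_{C^{p+2}}.
\]
Choose $b=8C_0+12$. For large $r$ the middle term is absorbed, and \eqref{mom} follows.
\end{proof}

The second lemma is a logarithmic derivative estimate with explicit dependence on the dimension. We write $\mathbb E$ for the mean over $t\in[-1,1]^N$ and $\Xi(g)=\sum_i|\partial_{t_i}g/g|$.

\begin{lemma}\label{logder}
Let $g$ be holomorphic in $\{t\in\C^N:\max|t_i|<4\}$, with $g(0)\ne0$ and $|g|\le e^\beta|g(0)|$, where $\beta\ge1$. Then $\mathbb E\log(1+\Xi(g))\le C\log(2N\beta)$ with an absolute constant $C$.
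\end{lemma}

\begin{proof}
First let $f$ be holomorphic in $|z|<4$, with $|f|\le1$ and $|f(0)|=e^{-\alpha}$. By Jensen's formula it has at most $C\alpha$ zeros $z_j$ in $|z|\le2$, and the mean of $|\log|f||$ on $|z|=2$ is at most $\alpha$. For $|z|\le1$ the Poisson--Jensen formula gives
\[
\log\frac1{|f|}\le C\alpha+\sum_j\log\frac C{|z-z_j|},\qquad
\Big|\frac{f'}f\Big|\le C\alpha+\sum_j\frac1{|z-z_j|}.
\]
Hence
\begin{equation}\label{onevar}
\int_{-1}^1\log\frac1{|f|}\,dx\le C\alpha,\qquad\int_{-1}^1\Big|\frac{f'}f\Big|^{1/2}dx\le C(1+\alpha).
\end{equation}
Normalize $\sup|g|=1$. Write $t=\sigma v$ with $\sigma=\max|t_i|$. The variable $\sigma$ is independent of $v$ and has density $N\sigma^{N-1}\le N$. The first inequality in \eqref{onevar}, for $f(z)=g(zv)$, gives $\mathbb E\log(1/|g|)\le CN\beta$. The same bound holds for the restriction of $g$ to $t_i=0$. The second inequality, used in the variable $t_i$, now gives $\mathbb E|\partial_{t_i}g/g|^{1/2}\le CN\beta$. Thus $\mathbb E(1+\Xi(g))^{1/2}\le CN^2\beta$, and concavity of the logarithm finishes the proof.
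\end{proof}

We now prove Theorem~\ref{generic}.

\begin{proof}
By Baire's theorem it suffices to show that, for each $n\in\mathbb N$ and $J\in\mathcal J$, the following conditions on $\ell$ are open and dense:
\begin{itemize}
\item[(A)] \eqref{growth} holds on some circle of radius $\rho>n$ which is free of resonances;
\item[(B)] all resonances in $|\omega|\le n$ are simple.
\end{itemize}
Openness follows from continuity of $T$ and from Rouch\'e's theorem. For density, fix $\ell^0$ and $p$ and take the family of Lemma~\ref{moments} with $r$ large. In view of \eqref{near}, it is enough to find, for each of the two conditions, a point $t\in[-1,1]^N$ where it holds. Constants below do not depend on $r$. Put $V_i=\partial_{t_i}V=\diag(\varphi_ia,0)$.

\emph{Condition} (A). Fix $\omega$ with $r/2\le|\omega|\le r$ and $D(\omega,0)\ne0$, where the second argument is $t$. Let $Y=T(\omega,t)J$ and $F(t)=\langle Y,J\rangle$. By \eqref{recip},
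\[
\partial_{t_i}F=\langle V_iY,Y\rangle=\int_\Omega\varphi_i\,aY_1\cdot Y_1\,dx.
\]
Choose $\gamma\in\{1,-1\}$ with $|F(0)-\gamma|\ge1$. By \eqref{det}, the functions $g_1=(F-\gamma)D$ and $g_2=D$ satisfy the hypotheses of Lemma~\ref{logder} with $\beta(\omega)=r^C+|\log|D(\omega,0)||$. For almost every $t$,
\[
|\partial_{t_i}F|\le|F-\gamma|\big(\Xi(g_1)+\Xi(g_2)\big)\le C(1+\|Y\|)\big(\Xi(g_1)+\Xi(g_2)\big).
\]
Insert this in \eqref{mom} and divide by $1+\|Y\|$. We get
\[
1+\|Y\|\le r^C(1+\Xi(g_1))(1+\Xi(g_2)),
\]
and so $\mathbb E\log(1+\|Y\|)\le C\log r+C\log\beta(\omega)$.

Since $D(0,0)=1$, the mean of $\log|D(\omega,0)|$ on $|\omega|=\rho$ is nonnegative. By \eqref{det} the mean of $\beta$ is then at most $r^C$, and the mean of $\log\beta$ is at most $C\log r$. Therefore
\[
\mathbb E\ \frac2r\int_{r/2}^r\int_0^{2\pi}\log\big(1+\|T(\rho e^{i\vartheta},t)J\|\big)\,d\vartheta\,d\rho\le C\log r.
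\]
For some $t$, the inner integral is at most $2C\log r<\sqrt\rho$ on a set of radii of positive measure. Only finitely many of these circles contain a resonance, so (A) holds.

\emph{Condition} (B). The inverses of $A(0)$ are uniformly bounded, so for large $r$ no medium of the family has a resonance in $|\omega|\le1/r$. Choose a circle of radius between $n$ and $n+1$ with no resonance for $t=0$. For real $t$ in a small neighbourhood of $0$, the total multiplicity of the resonances inside it is constant. Choose $t^*$ in this neighbourhood where the number of distinct ones is largest. For real $t$ near $t^*$ none of them can split. Hence each is a smooth function $\omega(t)$ and has constant multiplicity.

Fix one of them, and let $m$ be the largest order of the pole of $T$ at $\omega(t)$ for $t$ near $t^*$. Then $T=(\omega-\omega(t))^{-m}\tilde T(\omega,t)$, with $\tilde T$ holomorphic in $\omega$ and, by Cauchy's formula, smooth in $t$. Take $t$ with $Q=\tilde T(\omega(t),t)\ne0$. The operator $Q$ is symmetric and $A(\omega(t))Q=0$. Comparing the terms of order $-2m$ in $\partial_{t_i}T=TV_iT$ gives
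\[
QV_iQ=0\quad\text{if }m\ge2,\qquad QV_iQ=(\partial_{t_i}\omega)Q\quad\text{if }m=1.
\]
If $Q$ has rank at least two, there is $g$ with $Qg\ne0$ and $\langle Qg,g\rangle=0$, since a complex quadratic form in two variables has a nontrivial zero. Thus, if $m\ge2$ or the rank is at least two, there is a resonant state $Y=Qg$ with $\langle V_iY,Y\rangle=0$ for all $i$. This contradicts \eqref{mom} with $J=0$. So $\omega(t)$ is simple, and by constancy of the multiplicity so is $\omega(t^*)$. Hence (B) holds at $t^*$.
\end{proof}

\section{Proof of completeness and uniqueness}\label{sec4}

From now on $M$ is a medium \eqref{class} with $\ell\in\cR$, and primes refer to the second medium and source. We first prove Theorem~\ref{thm2}.

\begin{proof}
Simplicity is part of Theorem~\ref{generic}, and $X_j\in\cD$ because $\omega_jMX_j=LX_j$. Every continuous linear functional on $H(\curl,\Omega)^2$ has the form
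\[
h(Z)=\langle F_0,Z\rangle+\langle F_1,LZ\rangle,\qquad F_0,F_1\in L^2(\Omega)^6.
\]
We will show that
\begin{equation}\label{dual}
h(X_j)=0\ \text{for all }j\quad\Longrightarrow\quad h(Z)=\langle M\nabla q,Z\rangle\ \text{for some }q\in H_0^1(\Omega)^2.
\end{equation}
Such a functional vanishes on $\cD$, so the theorem follows from \eqref{dual} and the Hahn--Banach theorem.

Let $J\in\mathcal J$ and $f(\omega)=h(T(\omega)J)$. By \eqref{res}, $f$ is entire. For $\Im\omega\ge1$ and $\Psi=M^{-1}J\in C_0^\infty(\Omega)^6$,
\[
\cA^kT(\omega)J=-\cA^k\Psi+(\cA-\omega)^{-1}\cA^{k+1}\Psi,\qquad k=0,1,
\]
so $f$ is bounded there. Since $LTJ=\omega(MTJ+J)$, we have $|f|\le C(1+|\omega|)(1+\|TJ\|)$ everywhere. By \eqref{growth} and subharmonicity, $\log|f|\le C\sqrt\rho$ on $|\omega|\le\rho/2$ for a sequence $\rho\to\infty$. The Phragm\'en--Lindel\"of theorem for a half-plane needs only an $o(\rho)$ bound along a sequence of radii. It shows that $f$ is bounded in $\Im\omega\le1$ as well. Hence $f$ is constant.

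Put $U(\omega)=T(\omega)(F_0+\omega MF_1)$. By symmetry, $f(\omega)=\langle U(\omega)+\omega F_1,J\rangle$. As $\mathcal J$ is dense, $U(\omega)+\omega F_1$ is independent of $\omega$ in $\Omega$. Extend $U$ to $\R^3$ by \eqref{LS} and expand $U=\sum U_k\omega^k$ near $0$. Then
\[
U_1=-F_1,\qquad U_2=U_3=0\qquad\text{in }\Omega,
\]
while in $\R^3$
\[
LU_0=0,\quad LU_1=MU_0+F_0,\quad LU_2=M(U_1+F_1),\quad LU_3=MU_2.
\]
In particular $U_2$ and $U_3$ have zero tangential traces on $\partial\Omega$. The coefficient of $\omega^k$ in the kernel of $\cG(\omega)$ is homogeneous of degree $k-3$, so $U_k=O(|x|^{k-3})$ at infinity. We integrate by parts twice over $\{|x|<R\}\setminus\bar\Omega$:
\[
\int|U_1|^2=\int LU_2\cdot\bar U_1=\int U_2\cdot\bar U_0+O(R^{-1})=\int LU_3\cdot\bar U_0+O(R^{-1})=O(R^{-1}).
\]
Thus $U_1=0$ and $U_0=LU_1=0$ outside $\Omega$. So $U_1$ has zero tangential trace, and
\[
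h(Z)=\langle LU_1-MU_0,Z\rangle-\langle U_1,LZ\rangle=-\langle MU_0,Z\rangle.
\]
The field $U_0$ is curl-free in $\R^3$ and vanishes on the connected exterior. Hence $U_0=-\nabla q$ with $q\in H^1_0(\Omega)^2$, which proves \eqref{dual}.
\end{proof}

As a consequence we can describe the sources which do not radiate:
\begin{equation}\label{silent}
T(\omega)J=0\ \text{outside }\Omega\ \text{for all }\omega\quad\Longrightarrow\quad J=M\nabla q,\quad q\in H_0^1(\Omega)^2.
\end{equation}
Indeed, \eqref{res} and \eqref{dark} give $\langle J,X_j\rangle=0$ for all $j$, and \eqref{dual} applies.

We next show that the exterior values of the resonant states determine the medium. We use two published uniqueness theorems for full boundary data.
\begin{itemize}
\item Caro and Zhou \cite[Theorem 1.1]{CZ}: two isotropic $C^1(\bar\Omega)$ media which agree to first order on $\partial\Omega$, and have the same set of tangential Cauchy data at one $\omega>0$, are equal.
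\item Kurylev, Lassas and Somersalo \cite{KLS}: two smooth media on $\bar\Omega$ with scalar impedance, whose time-dependent Maxwell systems with zero initial data have the same admittance map on $\partial\Omega\times(0,\infty)$, are related by \eqref{push}.
\end{itemize}

\begin{lemma}\label{transfer}
Let $M'$ be a medium. Suppose that for each $j$ there is a solution of $(L-\omega_jM')X_j'=0$ in $\R^3$ with $X_j'=X_j$ outside $\Omega$. Then {\rm(a)} and the assertions about the media in {\rm(b), (c)} of Theorem~\ref{thm1} hold.
\end{lemma}

\begin{proof}
By Green's formula,
\[
(\omega_j-\bar\omega_k)\langle MX_j,\bar X_k\rangle=\langle LX_j,\bar X_k\rangle-\langle X_j,L\bar X_k\rangle
\]
depends only on the tangential traces. These are the same for the primed fields. Since $\Im(\omega_j-\bar\omega_k)<0$, we get $\langle MX_j,\bar X_k\rangle=\langle M'X_j',\bar X_k'\rangle$ for all $j,k$. So $WX_j=X_j'$ defines a linear isometry from the span of the $X_j$ in $L^2(\Omega;M\,dx)$ into $L^2(\Omega;M'dx)$. It preserves tangential traces and satisfies $WM^{-1}L=M'^{-1}LW$. Hence it is bounded in the $H(\curl,\Omega)^2$ norms.

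Let $(L-\omega M)Z=0$ in $\Omega$, with $\omega\ne0$ and $Z\in H(\curl,\Omega)^2$. Then $Z\in\cD$, so by Theorem~\ref{thm2} it is a limit of finite sums $Z_n$ of resonant states. The fields $WZ_n$ converge in $H(\curl,\Omega)^2$ to a field $Z'$ with the same tangential traces as $Z$, and
\[
(M'^{-1}L-\omega)Z'=\lim W(M^{-1}L-\omega)Z_n=0.
\]
Thus the admittance maps agree wherever both are defined, which is (a). At such an $\omega>0$ the Cauchy data sets are the graphs of these maps, so \cite{CZ} applies. The maps for $\Im\omega>0$ determine the time-dependent admittance map by the Fourier--Laplace transform, so \cite{KLS} applies.
\end{proof}

Below, $Y(\omega)=T(\omega)J$ and $Y'(\omega)=T'(\omega)J'$ are regarded as meromorphic functions with values in $L^2_{loc}(\R^3)$.

\begin{lemma}\label{poles}
Suppose that $J$ satisfies \eqref{excite} and that $Y'=mY$ outside $\Omega$, where $m(\omega)$ is a scalar meromorphic function with no zeros in $\Im\omega<0$. Then the hypothesis of Lemma~\ref{transfer} holds.
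\end{lemma}

\begin{proof}
By \eqref{res} and \eqref{dark}, the restriction of $mY$ to the exterior has a pole at $\omega_j$, and its leading coefficient is a nonzero multiple of $X_j$. So $Y'$ has a pole at $\omega_j$. Its leading coefficient $Z$ solves $(L-\omega_jM')Z=0$ in $\R^3$. By \eqref{dark} for $M'$, it is not identically zero outside $\Omega$. It is therefore a nonzero multiple of $X_j$ there.
\end{proof}

We now prove Theorem~\ref{thm3}.

\begin{proof}
(i) For $K_*<\omega<K$, the exterior field $Y'-Y$, extended by zero across $\Gamma$, solves the vacuum equations locally and so is real analytic. Hence it vanishes on the whole exterior. By continuation in $\omega$, Lemmas~\ref{poles} and \ref{transfer} apply with $m=1$. In cases (b) and (c) we may then assume $M'=M$, after a transformation \eqref{push} if necessary. Now apply \eqref{silent} to $J'-J$.

(ii) The incident field is $U=(q,-i\theta\times q)e^{-i\omega\theta\cdot x}$, and the scattered field has source $\omega VU$. By \eqref{far},
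\[
q\cdot E^s_\infty(\theta,\omega)=\frac{\omega^2}{4\pi}\langle(V+VT(\omega)V)U,U\rangle.
\]
This function is meromorphic in $\omega$ and real analytic on the connected manifold of pairs $(\theta,q)$. So the data of the two media agree everywhere. By \eqref{res}, the residue at $\omega_j$ is $\omega_j^2\langle VX_j,U\rangle^2/4\pi$. By the remark after \eqref{far}, the numbers $\langle VX_j,U\rangle$ determine $X_j=\cG(\omega_j)VX_j$ outside $\Omega$. In particular they do not all vanish, by \eqref{dark}. Thus $\omega_j$ is a resonance of $M'$, and it is simple by assumption. Its normalized state satisfies $\langle V'X_j',U\rangle^2=\langle VX_j,U\rangle^2$. By analyticity the square roots agree up to a sign independent of $(\theta,q)$. So $X_j'=\pm X_j$ outside $\Omega$, and Lemma~\ref{transfer} applies.
\end{proof}

\section{Recovery of the phase}\label{sec5}

We first specify the residual set of sources. Let $h_\Omega(v)=\sup_{x\in\Omega}x\cdot v$. A \emph{rational frame} is a positively oriented orthonormal basis $(e_1,e_2,e_3)$ with rational coordinates. Such frames form a countable dense set. To each we attach the complexified great circle $\theta(z)=e_1\cos z+e_2\sin z$, $z\in\C$, on which $E_\infty$ is defined by \eqref{far}.

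\begin{lemma}\label{sources}
For a residual set of $(J_\ep,J_\mu)\in\cE^6$, condition \eqref{excite} and the following hold.
\begin{itemize}
\item[\rm(S1)] For every rational $\omega>0$ and rational frame, the vector $E_\infty(\theta(z),\omega)$ is nonzero for all $z\in\C$.
\item[\rm(S2)] For the same $\omega$ and frames, $\displaystyle\limsup_{y\to+\infty}\frac{\log|E_\infty(\theta(iy),\omega)|}{\sinh y}\ge\omega h_\Omega(e_2)$.
\item[\rm(S3)] For every $\omega\in\C\setminus\{0\}$ which is not a resonance, $Y(\omega)\not\equiv0$ outside $\Omega$.
\item[\rm(S4)] There is no $\tau\in\R\setminus\{0\}$ such that $e^{-it\cA}M^{-1}J$ vanishes outside $\Omega$ for all $t$ between $0$ and $\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition \eqref{excite} removes countably many closed proper subspaces. For the other conditions we use dipoles. Let $x_0\in\Omega$, $g\in\C^6$, and let $\chi\in C_0^\infty(\Omega)$ equal $1$ near $x_0$. For a fixed nonresonant $\omega\ne0$, put
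\[
X=(1-\chi)\,\omega^{-1}\cG(\omega)(g\delta_{x_0}).
\]
Then $J=(L-\omega M)X$ is smooth and vanishes outside $\Omega$, and $\omega X$ solves \eqref{LS}. If $\omega>0$, the currents can be made real without changing the exterior field: add $-\omega^{-1}\ep^{-1}\Im J_\ep$ to $E$ and $\omega^{-1}\mu^{-1}\Im J_\mu$ to $H$ in \eqref{max}. In particular, at a fixed $\omega>0$,
\begin{equation}\label{dipole}
e^{-i\omega\theta\cdot x_0}(\alpha e_3+\beta\,\theta\times e_3),\qquad\theta=\theta(z),
\end{equation}
is the far field on the circle of a source in $\cE^6$ which depends real-linearly on $(\alpha,\beta)\in\C^2$.

(S1) Fix $\omega$ and the frame. By periodicity, absence of zeros in $|\Im z|\le n$ is an open condition. Since $\theta\cdot E_\infty=0$, any far field has the form \eqref{dipole} with entire functions $\alpha(z),\beta(z)$. The image of $z\mapsto(\alpha(z),\beta(z))$ has measure zero in $\C^2$. So adding a suitable arbitrarily small source of the above type removes all zeros.

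(S2) If (S2) fails, then for some $\omega$, some frame and some $n\in\mathbb N$,
\[
|E_\infty(\theta(iy),\omega)|\le n\exp\big((\omega h_\Omega(e_2)-1/n)\sinh y\big)\qquad\text{for all }y\ge0.
\]
The sources satisfying this bound form a closed convex symmetric set. If it had an interior point, every source would satisfy the bound up to a constant factor. But \eqref{dipole} with $\alpha=1$, $\beta=0$ has modulus $\exp(\omega\,x_0\cdot e_2\sinh y)$ at $z=iy$, and $x_0\cdot e_2$ can be arbitrarily close to $h_\Omega(e_2)$.

(S3) Fix a nonresonant $\omega_*\neq0$. By the dipole construction, $J\mapsto Y(\omega_*)|_{B\setminus\Omega}$ has rank at least three on the complexification of $\cE^6$. So it has real rank at least three on $\cE^6$. Choose sources $J^1,J^2,J^3$ from this space and a continuous real-linear map $\pi:L^2(B\setminus\Omega)^6\to\R^3$ such that the vectors $\pi(T(\omega)J^k)$ form a basis for all $\omega$ in a small closed disc around $\omega_*$. Given $J$, consider those $\sigma\in\R^3$ for which $J+\sum\sigma_kJ^k$ violates (S3) somewhere in the disc. They lie in the image of a smooth map from the disc to $\R^3$, which has measure zero. Thus (S3) on this disc is a dense condition. It is open by compactness, and countably many discs suffice.

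(S4) It is enough to take $\tau=\pm1/n$. Each such $\tau$ excludes a closed subspace, and we show that it is proper. Otherwise, by duality, for every $\Psi\in C_0^\infty(\R^3\setminus\bar\Omega)^6$ the wave $e^{it\cA}\Psi$ vanishes in $\Omega$ for $t$ between $0$ and $\tau$. It then equals the vacuum wave $e^{itL}\Psi$. For $t\ne0$ the Fourier multiplier $e^{itL}$ is not a polynomial, so the support of its convolution kernel contains a point $w\ne0$. Since $\Omega$ is bounded, there is $x\in\Omega$ with $x-w\notin\bar\Omega$. Hence $e^{itL}\Psi\not\equiv0$ in $\Omega$ for some such $\Psi$, a contradiction.
\end{proof}

\begin{lemma}\label{phase}
Suppose that {\rm(S1), (S2)} hold, $\omega>0$ is rational, and $E_\infty'\otimes\overline{E_\infty'}=E_\infty\otimes\overline{E_\infty}$ on $S^2$. Then $E'_\infty(\cdot,\omega)=cE_\infty(\cdot,\omega)$ for a constant $c$ with $|c|=1$.
\end{lemma}

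\begin{proof}
Fix a rational frame. The two far fields are parallel at $\theta(z)$ for real $z$, hence for all $z$. By (S1), $E'_\infty(\theta(z))=\zeta(z)E_\infty(\theta(z))$ with $\zeta$ entire and $2\pi$-periodic. Since $|\zeta|=1$ on $\R$, we have $\zeta(z)\overline{\zeta(\bar z)}=1$. So $u=\log|\zeta|$ is harmonic, periodic and zero on $\R$, and therefore
\[
u(x+iy)=-Ny+\sum_{n\ge1}(\alpha_n\cos nx+\beta_n\sin nx)\sinh ny.
\]
By \eqref{far},
\begin{equation}\label{PW}
|E_\infty(\theta)|+|E'_\infty(\theta)|\le C|\theta|^2e^{\omega h_\Omega(\Im\theta)},\qquad
\Im\theta(x+iy)=(e_2\cos x-e_1\sin x)\sinh y.
\end{equation}
Let $f\not\equiv0$ be a component of $E_\infty(\theta(z))$. The integral of $\log|f(x+iy)|$ over a period is convex in $y$, so it is at least $-C(1+y)$ for $y\ge0$. Together with \eqref{PW} this gives $\int_0^{2\pi}|\log|f||\,dx\le Ce^y$. Applying \eqref{PW} to $\zeta f$, we get $\int_0^{2\pi}u^+dx\le Ce^y$. As the mean of $u$ is $-Ny$, also $\int_0^{2\pi}|u|\,dx\le Ce^y$. Hence $\alpha_n=\beta_n=0$ for $n\ge2$, that is,
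\[
u=-Ny+b\cdot\Im\theta(z)
\]
for a real vector $b$ in the span of $e_1,e_2$.

Now (S2) and the bound \eqref{PW} for $E'_\infty$ give $b\cdot e_2\le0$. The frames obtained by quarter turns about $e_3$ are rational and give the same circle. So $b\cdot v\le0$ for $v=\pm e_1,\pm e_2$, and $b=0$. Thus $\zeta(z)$ is a constant times $e^{iNz}$, and $N$ is an integer by periodicity.

On a small disc of $S^2$ where $E_\infty\ne0$, write $E_\infty'=e^{i\phi}E_\infty$ with $\phi$ real and smooth. We have shown that the derivative of $\phi$ is an integer along a dense set of unit tangent vectors. By continuity this holds along all of them. As the derivative is linear in the direction, it vanishes. So $\phi$ is constant, and the lemma follows by analyticity on $S^2$.
\end{proof}

We are ready to prove Theorem~\ref{thm1}.

\begin{proof}
Let the source be as in Lemma~\ref{sources}. By real analyticity the data \eqref{stokes} agree for all $\theta\in S^2$ and $\omega>0$. By Lemma~\ref{phase}, for each rational $\omega>0$ the exterior field $Y'(\omega)$ is a unimodular multiple of $Y(\omega)$. Choose $\Psi\in C_0^\infty(\R^3\setminus\bar\Omega)^6$ with $\int Y(\omega)\cdot\Psi\,dx\not\equiv0$, and put
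\[
m(\omega)=\int Y'(\omega)\cdot\Psi\,dx\Big/\int Y(\omega)\cdot\Psi\,dx.
\]
This function is meromorphic. By the identity theorem,
\begin{equation}\label{mult}
Y'=mY\ \text{outside }\Omega,\qquad m(\omega)\overline{m(\bar\omega)}=1.
\end{equation}
In the upper half-plane $Y'$ is holomorphic, so by (S3) the function $m$ has no poles there. By \eqref{mult} it has no zeros in the lower half-plane. Lemmas~\ref{poles} and \ref{transfer} now give (a) and the assertions about the media in (b) and (c).

It remains to prove \eqref{gauge}, and we may assume $M'=M$. Then $Y'$ has only first order poles, and only at the $\omega_j$. By \eqref{excite} and (S3), $m$ has no nonreal poles. It has no real ones since $|m|=1$ on $\R$. So $m$ is entire, and by \eqref{mult} it has no zeros.

The field $Y'-mY$ is supported in $\bar\Omega$ and satisfies $(L-\omega M)(Y'-mY)=\omega(J'-mJ)$. For nonreal $\omega$ it is therefore given by the resolvent of $\cA$, in the lower half-plane as well as in the upper one. For any $\Psi\in C_0^\infty(\R^3\setminus\bar\Omega)^6$ let
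\[
f_J(\omega)=\int(\cA-\omega)^{-1}M^{-1}J\cdot\Psi\,dx,\qquad\omega\notin\R,
\]
and define $f_{J'}$ in the same way. We have just shown that $f_{J'}=mf_J$.

Both functions are Cauchy transforms of finite measures, so they are of bounded type in the upper half-plane. Choosing $\Psi$ as at the start, we see that $m$ is of bounded type there too. Since $m$ is entire, has no zeros and is unimodular on $\R$, the Nevanlinna factorization gives $m(\omega)=ce^{i\tau\omega}$ with $|c|=1$ and $\tau\in\R$.

Suppose that $\tau\ne0$. Then in one of the two half-planes, for every $\Psi$,
\[
|f_J(\omega)|=|f_{J'}(\omega)|/|m(\omega)|\le C_\Psi\,e^{-|\tau\Im\omega|}/|\Im\omega|.
\]
There $f_J$ is, up to a constant factor, the one-sided Fourier--Laplace transform of $t\mapsto\int e^{-it\cA}M^{-1}J\cdot\Psi\,dx$. By the Paley--Wiener theorem this function vanishes on $(0,|\tau|)$ or on $(-|\tau|,0)$, according to the half-plane. This contradicts (S4). Hence $m=c$, and \eqref{silent} applied to $J'-cJ$ gives \eqref{gauge}.
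\end{proof}

\section{Conclusion and discussion}\label{sec6}

We have shown that the phaseless radiation of one generic source in a generic body determines the result of every active experiment on that body. For isotropic media and for media with scalar impedance it determines the body and the source, up to the natural transformations.

The conclusion fails for some media, even when the phase is known. Let $\Omega=\{|x|<3\}$, let $\ep,\mu$ be scalar and radial, and put $\eta=1/\mu$. For $J_\mu=0$, $J_\ep=r^{-1}j(r)\,\theta\times\mathbf e_3$ and $E=r^{-1}u(r)\,\theta\times\mathbf e_3$, system \eqref{max} becomes
\begin{equation}\label{ode}
-(\eta u_r)_r+2\eta r^{-2}u-\omega^2\ep u=i\omega j.
\end{equation}
Take $\eta-1\in C_0^\infty(1,2)$, and consider the transfer matrix of \eqref{ode} across $[1,2]$ at $\omega=0$, in the basis $r^2,r^{-1}$. At $\eta=1$ its off-diagonal entries vanish. Their differentials are nonzero multiples of $\int r^2\dot\eta\,dr$ and $\int r^{-4}\dot\eta\,dr$, which are independent. By the implicit function theorem the matrix is diagonal for some $\eta\not\equiv1$ close to $1$.

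For this $\eta$ there are positive static solutions $u_0,u_1$ which equal $r^2,r^{-1}$ for $r>2$ and are multiples of these for $r<1$. Put
\[
s=(u_0/u_1)^{1/3},\qquad w=u_0/s^2,\qquad \ep=\eta s_r^2.
\]
The Wronskian identity gives $\eta w^2s_r=1$, so $s$ is increasing and $\ep$ is positive. Moreover $\ep$ is constant for $r<1$, while $s=r$ and $w=\ep=1$ for $r>2$. For $u=w\,v(s)$ we have
\[
-(\eta u_r)_r+2\eta r^{-2}u=\ep w\,(-v_{ss}+2s^{-2}v),
\]
because both sides have the same leading coefficient and the same kernel. Hence, if $v$ is the outgoing solution of the vacuum version of \eqref{ode} with $0\ne j_0\in C_0^\infty(0,2)$, then $u$ solves \eqref{ode} with $j=\ep w\,j_0(s)$. Two different isotropic media, with divergence-free sources, thus give identical nonzero exterior fields at all wave numbers.

Several questions are not settled here. Without scalar impedance we recover the admittance map, but we do not recover the tensors from it. The domain $\Omega$ is assumed known. A generic medium and source fill it, and this is what removes the usual translation ambiguity of phaseless data. In the backscattering theorem we have not excluded competing media with multiple resonances. Finally, the category argument gives no stability estimate. It would be interesting to know whether the increasing stability found in \cite{IW} has a counterpart when the medium is unknown.

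\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993).
\bibitem{BLZ} G. Bao, P. Li and Y. Zhao, Stability for the inverse source problems in elastic and electromagnetic waves, \emph{J. Math. Pures Appl.} 134 (2020).
\bibitem{BLT} G. Bao, J. Lin and F. Triki, A multi-frequency inverse source problem, \emph{J. Differential Equations} 249 (2010).
\bibitem{CZ} P. Caro and T. Zhou, Global uniqueness for an IBVP for the time-harmonic Maxwell equations, \emph{Anal. PDE} 7 (2014); arXiv:1210.7602.
\bibitem{CIL} J. Cheng, V. Isakov and S. Lu, Increasing stability in the inverse source problem with many frequencies, \emph{J. Differential Equations} 260 (2016).
\bibitem{CH} T. Christiansen and P. D. Hislop, The resonance counting function for Schr\"odinger operators with generic potentials, \emph{Math. Res. Lett.} 12 (2005).
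\bibitem{DLU} Y. Deng, H. Liu and G. Uhlmann, On an inverse boundary problem arising in brain imaging, \emph{J. Differential Equations} 267 (2019).
\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, AMS, 2019.
\bibitem{ER} G. Eskin and J. Ralston, The inverse backscattering problem in three dimensions, \emph{Comm. Math. Phys.} 124 (1989).
\bibitem{F} A. Feizmohammadi, Reconstruction of 1D evolution equations and their initial data from one passive measurement, \emph{SIAM J. Math. Anal.} (2025).
\bibitem{FK} A. Feizmohammadi and K. Krupchyk, Inverse spectral problems with sparse data and applications to passive imaging on manifolds, arXiv:2507.22723.
\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, AMS, 1969.
\bibitem{IW} V. Isakov and J.-N. Wang, Uniqueness and increasing stability in electromagnetic inverse source problems, \emph{J. Differential Equations} 283 (2021), 110--135.
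\bibitem{Ke} M. V. Keldysh, On the completeness of the eigenfunctions of some classes of non-selfadjoint linear operators, \emph{Russian Math. Surveys} 26 (1971).
\bibitem{KU} Y. Kian and G. Uhlmann, Determination of the sound speed and an initial source in photoacoustic tomography, \emph{Trans. Amer. Math. Soc.} 378 (2025).
\bibitem{Kl} M. V. Klibanov, Phaseless inverse scattering problems in three dimensions, \emph{SIAM J. Appl. Math.} 74 (2014).
\bibitem{KZ} F. Klopp and M. Zworski, Generic simplicity of resonances, \emph{Helv. Phys. Acta} 68 (1995).
\bibitem{KLS} Y. Kurylev, M. Lassas and E. Somersalo, Maxwell's equations with a polarization independent wave velocity: direct and inverse problems, \emph{J. Math. Pures Appl.} 86 (2006).
\bibitem{La} P. Lalanne et al., Light interaction with photonic and plasmonic resonances, arXiv:1705.02433.
\bibitem{LLY} P. T. Leung, S. Y. Liu and K. Young, Completeness and orthogonality of quasinormal modes in leaky optical cavities, \emph{Phys. Rev. A} 49 (1994).
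\bibitem{LU} H. Liu and G. Uhlmann, Determining both sound speed and internal source in thermo- and photo-acoustic tomography, \emph{Inverse Problems} 31 (2015).
\bibitem{Mo} A. Moradifam, Simultaneous recovery of the initial source and sound speed for the wave equation under a constitutive constraint, arXiv:2607.19799.
\bibitem{NW} T. Nguyen and J.-N. Wang, Quantitative uniqueness estimate for the Maxwell system with Lipschitz anisotropic media, \emph{Proc. Amer. Math. Soc.} 140 (2012).
\bibitem{No} R. G. Novikov, Explicit formulas and global uniqueness for phaseless inverse scattering in multidimensions, \emph{J. Geom. Anal.} 26 (2016).
\bibitem{RU} Rakesh and G. Uhlmann, Uniqueness for the inverse backscattering problem for angularly controlled potentials, \emph{Inverse Problems} 30 (2014).
\bibitem{Sa} C. Sauvan, T. Wu, R. Zarouf, E. A. Muljarov and P. Lalanne, Normalization, orthogonality and completeness of quasinormal modes of open systems: the case of electromagnetism, arXiv:2112.08103.
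\bibitem{Sj} J. Sj\"ostrand, Weyl law for semi-classical resonances with randomly perturbed potentials, \emph{M\'em. Soc. Math. Fr.} 136 (2014).
\bibitem{St} P. Stefanov, Generic uniqueness for two inverse problems in potential scattering, \emph{Comm. Partial Differential Equations} 17 (1992).
\bibitem{Wa} A. Walther, The question of phase retrieval in optics, \emph{Optica Acta} 10 (1963).
\bibitem{W} J.-N. Wang, Inverse backscattering problem for Maxwell's equations, \emph{Math. Methods Appl. Sci.} 21 (1998).
\bibitem{ZGLL} D. Zhang, Y. Guo, J. Li and H. Liu, Retrieval of acoustic sources from multi-frequency phaseless data, \emph{Inverse Problems} 34 (2018).
\end{thebibliography}

\end{document}
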